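\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\l{\lambda}
\def\sc{\sigma_c}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cW{\mathcal W}
\def\cK{\mathcal K}
\def\fe{\mathfrak e}
\def\fm{\mathfrak m}
\def\Mod{\operatorname{Mod}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2.\par\smallskip}

\title[Universality of self similar blow up]{Universality of the self similar blow up profile for slightly $L^2$ supercritical NLS equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the singularities of $i\partial_tu+\Delta u+|u|^{p-1}u=0$ for $p$ slightly larger than $p_c=1+\frac4N$. The data are arbitrary $H^1$ functions whose scale invariant size exceeds the ground state mass by at most a small constant independent of $p$. Each solution either stays bounded in $H^1$, or blows up at one point and converges after renormalization to one exact self similar profile, the same for all data. The same profile governs data of any mass whose $L^2$ critical evolution forms a single log-log bubble. The only spectral input is the Spectral Property of Merle and Rapha\"el, which is proved for $N=1$ and verified numerically in low dimensions.
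\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper concerns the singularities of the focusing equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad u(0)=u_0\in H^1(\R^N),
\end{equation}
when the scaling exponent $\sc=\frac N2-\frac2{p-1}$ is small and positive, that is, when $p$ is just above $p_c=1+\frac4N$. The Cauchy problem is locally well posed \cite{Caz}. We write $[0,T)$ for the maximal interval of existence. If $T<\infty$, then $\|\nabla u(t)\|_2\to\infty$ as $t\to T$. The flow preserves the $L^2$ norm, the energy and the momentum,
$$E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1},\qquad \mathbf P(u)=\Im\int\bar u\nabla u .$$
We denote by $Q_p$ the positive radial $H^1$ solution of $\Delta Q_p-Q_p+Q_p^p=0$, and set $Q=Q_{p_c}$.

\subsection{The $L^2$ critical case}

For $p=p_c$, log-log blow up was first constructed by Perelman \cite{P}. Merle and Rapha\"el \cite{MR1,MR3,MR4,MR5} then proved that it is universal near the ground state. Every negative energy solution with mass slightly above that of $Q$ blows up, and for suitable parameters and some $u^*\in L^2$,
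\begin{equation}\label{loglog}
\begin{gathered}
u(t)-\frac{e^{i\gamma(t)}}{\l(t)^{N/2}}Q\Big(\frac{\cdot-x(t)}{\l(t)}\Big)\to u^*\ \text{ in }L^2,\\
\l(t)\simeq\frac1{\|\nabla u(t)\|_2}\simeq\sqrt{\frac{T-t}{\log|\log(T-t)|}} .
\end{gathered}
\end{equation}
Their theory rests on the following statement, in which $D=\frac N2+y\cdot\nabla$ and $(g,h)=\Re\int g\bar h$.

\medskip\noindent{\bf Spectral Property.} {\it There is $c>0$ such that
$$H(\e):=\int|\nabla\e|^2+\frac2N\int Q^{\frac4N-1}(y\cdot\nabla Q)\Big[\big(1+\tfrac4N\big)(\Re\e)^2+(\Im\e)^2\Big]\geq c\int\big(|\nabla\e|^2+e^{-|y|}|\e|^2\big)$$
for all $\e\in H^1$ orthogonal to $Q$, $DQ$, $y_jQ$, $iDQ$, $iD^2Q$ and $i\partial_jQ$, $1\le j\le N$.}

\medskip
It is proved in \cite{MR1} for $N=1$. In low dimensions it has been verified numerically \cite{FMR}, and \cite{MRS} uses it on that basis for $N\le5$.

\subsection{The supercritical case}

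For $\sc>0$, typical singularities are expected to be self similar \cite{SS}. If $b>0$ and
\begin{equation}\label{selfsim}
\Delta\Phi-\Phi+ib\Big(\frac2{p-1}+y\cdot\nabla\Big)\Phi+|\Phi|^{p-1}\Phi=0,
\end{equation}
then $\l^{-\frac2{p-1}-\frac ib}\Phi(x/\l)$ with $\l=\sqrt{2b(T-t)}$ solves the equation in \eqref{nls}.

For small $\sc$, Merle, Rapha\"el and Szeftel \cite{MRS} found an open set of $H^1$ data that blow up at this rate. Their data lie within a power of $\sc$ of a prepared profile, and convergence of the renormalized solution was left open. Following Kopell and Landman \cite{KL}, Bahri, Martel and Rapha\"el \cite{BMR} constructed finite energy solutions of \eqref{selfsim} near $Q$. Li \cite{Li1,Li2} proved that they are asymptotically stable, in a neighborhood that depends on $p$. For $N=p=3$, profiles have been obtained with computer assistance \cite{DS,DF}. Other scenarios exist as well: the collapsing rings of \cite{MRS2,HPR} blow up strictly faster.

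All these results describe specially chosen data. For general data, virial arguments show that blow up occurs, now even without symmetry or finite variance \cite{Y,Z}, but they do not describe the singularity. To our knowledge, no supercritical counterpart of the universality theorem of Merle and Rapha\"el was available. Even the singularity produced by $u_0=aQ_p$, with $a$ slightly larger than $1$, had not been identified.

\subsection{Statement of the results}

Let $X=\dot H^{1/4}\cap\dot H^1$. Throughout, $N\geq1$ is a dimension in which the Spectral Property holds.

\begin{Thm}[Universality of the blow up profile]\label{main}
There exist $\alpha^*,K>0$ and $p^*>p_c$ such that for each $p\in(p_c,p^*)$ one can find $b^*,\eta>0$, $c^*\in\mathbb C\setminus\{0\}$ and a radial solution $\Phi^*\in X$ of \eqref{selfsim} with $b=b^*$ and $\Phi^*(y)\sim c^*|y|^{-\frac2{p-1}-\frac i{b^*}}$ at infinity, with the following property. For every $u_0\in H^1$ such that
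\begin{equation}\label{size}
\|u_0\|_2^{1-\sc}\|\nabla u_0\|_2^{\sc}<\|Q\|_2+\alpha^*,
\end{equation}
exactly one of the following holds.

\smallskip
{\rm(i)} $T=\infty$ and $\|\nabla u(t)\|_2\le\sc^{-K}\|\nabla u_0\|_2$ for all $t\geq0$.

\smallskip
{\rm(ii)} $T<\infty$, and there are $x^*\in\R^N$ and $\gamma^*\in\R$ such that, with $\l^*(t)=\sqrt{2b^*(T-t)}$,
\begin{equation}\label{conv}
u(t,x)=\frac{e^{i\gamma^*}}{\l^*(t)^{\frac2{p-1}+\frac i{b^*}}}\big(\Phi^*+\e^*(t)\big)\Big(\frac{x-x^*}{\l^*(t)}\Big),\qquad \|\e^*(t)\|_X\le C(u_0)(T-t)^\eta .
\end{equation}
Moreover $u(t)$ converges in $L^2$ to a function $u^*$, and for small $R$,
\begin{equation}\label{trace}
\frac1{R^{2\sc}}\int_{|x|\le R}\Big|u^*(x^*+x)-c^*e^{i\gamma^*}|x|^{-\frac2{p-1}-\frac i{b^*}}\Big|^2dx\le C(u_0)R^{\eta}.
\end{equation}

The data that satisfy \eqref{size} and {\rm(ii)} form an open subset of $H^1$. As $p\to p_c$, we have $\Phi^*\to Q$ in $X$ and $b^*\log\sc\to-\pi$.
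\end{Thm}

The second result has no restriction on the size of the data.

\begin{Thm}[Data of arbitrary mass]\label{large}
Let $u_0\in H^1$, and suppose that its evolution with $p=p_c$ blows up in finite time as in \eqref{loglog}. Then there are $p_1>p_c$ and a neighborhood $\mathcal V$ of $u_0$ in $H^1$ such that conclusion {\rm(ii)} holds for all $p\in(p_c,p_1)$ and all data in $\mathcal V$.
\end{Thm}

\noindent{\it Comments on the results.}

\smallskip
{\it 1. The class of data.} Condition \eqref{size} is scale invariant and $\alpha^*$ does not depend on $p$. Any fixed $u_0\in H^1$ with $\|u_0\|_2<\|Q\|_2+\alpha^*$ satisfies it for $p$ close to $p_c$, whatever its energy. Within this class there is no type II blow up, no other profile and no unstable singularity. Some restriction is necessary when $N\geq2$, because the rings of \cite{MRS2} exist for the same exponents.

\smallskip
{\it 2. Examples.} Negative energy solutions are unbounded in $H^1$ \cite{DWZ}, so under \eqref{size} they all satisfy (ii). The data $aQ_p$ with $a>1$ blow up \cite{BC}, so they satisfy (ii) when $a-1$ is smaller than a constant independent of $p$.

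\smallskip
{\it 3. What is not proved.} We do not describe the bounded solutions in (i). The argument needs $\sc$ small and does not reach the case $N=p=3$. For $N\geq2$ it depends, as \cite{MRS} does, on the numerical verification of the Spectral Property.

\subsection{Strategy of the proof}

\step1{A family of exact profiles}
As in \cite{BMR}, we decouple the coefficient $\frac2{p-1}$ in \eqref{selfsim} from the power $p$. Replacing it by $\frac N2-\Gamma$, we obtain for each small $b$ an exact solution $\Phi_b$, radiation tail included, with $\Gamma=\Gamma(b)\approx e^{-\pi/b}$. We also prove that $\Gamma'>0$. Thus $\Phi_b$ solves \eqref{selfsim} up to a multiple of
$$\kappa=\sc-\Gamma(b),$$
and $\kappa$ has a single positive zero $b^*$.

\step2{Two monotonicity formulae}
We write the renormalized solution as $\Phi_b+\e$. The local virial identity of \cite{MR1} gives $\frac14\|yQ\|_2^2\,b_s\approx H(\e)+\|Q\|_2^2\kappa$, which refines the law $b_s\sim\sc-e^{-\pi/b}$ of \cite{MRS}. The second formula expresses the mass ejection discovered in \cite{MR4}, but we measure the ejection in frequency rather than in space. Frequency localized masses are a familiar tool, see for instance \cite{KTV}. Here we cut the mass of $\e$ at a frequency $b^{C_0}$ that moves with the solution. The resulting norm controls the nonlinear terms without Strichartz estimates, even when $\e$ is much larger than $b$. Since the profiles are exact, no source term remains when $\kappa=0$.

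\step3{A strict Lyapunov functional}
The two formulae combine into a functional that decays exponentially on a region whose size does not depend on $p$. We then show that a solution cannot concentrate much without entering this region.

\medskip
Section \ref{s2} constructs the profiles, Section \ref{s3} proves the two formulae, and Section \ref{s4} proves the theorems.

\medskip\noindent{\bf Notations.} We set $f(v)=|v|^{p-1}v$, $\Lambda=D-\sc$ and $E'(v)=-\Delta v-f(v)$. The constants $c,C>0$, and those in $\lesssim$ and $O(\cdot)$, depend only on $N$ unless stated otherwise. We have $X\subset L^{p+1}$, and a dyadic decomposition gives
\begin{equation}\label{crit}
|g|+\langle y\rangle|\nabla g|\le\langle y\rangle^{-\frac N2+\frac18}\quad\Longrightarrow\quad\|g\|_X\lesssim1 .
\end{equation}

We use the following classical facts \cite{Kw,W}. The function $Q_p$ depends continuously on $p$. Uniformly for $p$ near $p_c$, $Q_p\simeq\langle r\rangle^{-\frac{N-1}2}e^{-r}$, $Q_p'/Q_p\to-1$ at infinity, and the derivatives of $\log Q_p$ are bounded. The operator $L_+=-\Delta+1-pQ_p^{p-1}$ has no radial kernel. For $p=p_c$, its quadratic form is nonnegative on $Q^\perp$ and degenerates there only on the span of $DQ$ and $\nabla Q$. The operator $L_-=-\Delta+1-Q^{p_c-1}$ is nonnegative with kernel $\R Q$, and $L_-(yQ)=-2\nabla Q$.

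\section{Exact profiles and decomposition of the flow}\label{s2}

\subsection{Construction of the profiles}

We solve
\begin{equation}\label{prof}
\Delta\Phi-\Phi+ib(D-\Gamma)\Phi+f(\Phi)=0,
\end{equation}
which is \eqref{selfsim} when $\Gamma=\sc$. Let $r_b=|b|^{-1/2}$. We call $\{|y|\le r_b\}$ the core.

\begin{Prop}[Profiles]\label{profiles}
For $p\geq p_c$ close to $p_c$ and $|b|\le b_0$, with $b_0$ small, there are $\Gamma(b)\in\R$ and a radial, nowhere vanishing solution $\Phi_b$ of \eqref{prof}. They satisfy $\Phi_0=Q_p$, $\Phi_{-b}=\overline{\Phi_b}$, $\Gamma(0)=0$ and $\Gamma(-b)=\Gamma(b)$. The pair $(\Phi_b,\Gamma(b))\in X\times\R$ is $\mathcal C^1$ in $b$ and continuous in $(p,b)$. The following estimates hold uniformly in $p$.

{\rm(i)} $\Gamma(b)>0$ for $b>0$, and as $b\downarrow0$,
\begin{equation}\label{gamma}
b\log\Gamma(b)\to-\pi,\qquad b^2\Gamma'(b)/\Gamma(b)\to\pi .
\end{equation}

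{\rm(ii)} In the core, $|\nabla\Phi_b|\lesssim|\Phi_b|$, and for $k\le4$, as $b\to0$,
$$|\nabla^k(\Phi_b-Q_p)|+\big|\nabla^k\big(\partial_b\Phi_b+\tfrac i4|y|^2Q_p\big)\big|\le o(1)\,e^{-|y|/2}.$$

{\rm(iii)} For $|y|\geq r_b/2$, we have $|y||\nabla\Phi_b|\le|b|^{-C}|\Phi_b|$ and
$$\sum_{k\le2}|y|^k|\nabla^k\Phi_b|+\sum_{k\le1}|y|^k|\nabla^k\partial_b\Phi_b|\le e^{-cr_b}|y|^{-\frac N2+\frac18}.$$
For $b\ne0$, $|y|^{\frac N2-\Gamma+\frac ib}\Phi_b(y)$ has a nonzero limit at infinity.
\end{Prop}

\begin{proof}
It suffices to treat $b>0$. Put $\omega=1/b$, $r=|y|$, $z=r/r_b$ and $P=e^{iz^2/4}\Phi$. Then \eqref{prof} becomes
\begin{equation}\label{ode}
P_{zz}+\frac{N-1}zP_z+\Big(\frac{z^2}4-\nu+\omega|P|^{p-1}\Big)P=0,\qquad\nu=\omega+i\Gamma .
\end{equation}
Until step 4, $\Gamma\in[-e^{-\omega},e^{-\omega}]$ is a free parameter. The symbol $o(1)$ refers to $\omega\to\infty$.

\step1{The outgoing linear solution}
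For complex $\nu$ with $|\nu-\omega|\le\frac14$, let
$$G(z)=G_\nu(z)=\int e^{-\nu\tau}(\sin\tau)^{-N/2}e^{-\frac{z^2}4\cot\tau}\,d\tau,$$
along the path that goes from $0$ to $\frac\pi2$ and then vertically to $\frac\pi2+i\infty$. The Mehler kernel $k=(\sin\tau)^{-N/2}e^{-\frac{z^2}4\cot\tau}$ satisfies $\partial_\tau k=(\Delta+\frac{z^2}4)k$. Hence $G$ solves the linear part of \eqref{ode} for $z>0$. On the vertical half line $\tau=\frac\pi2+i\tau'$ we have $\sin\tau=\cosh\tau'$ and $\cot\tau=-i\tanh\tau'$, so this part of the integral is $O(e^{-\pi\omega/2})$.

At $z=1$, put $\tau=x/(2\sqrt\omega)$. The main exponent is $-\frac{\sqrt\omega}2(x+\frac1x)$, so the integral concentrates at $x=1$. This gives
\begin{equation}\label{G1}
|G(1)|=e^{O(\sqrt\omega)},\qquad \frac{G_\nu(1)}{G_\omega(1)}=1+o(1),\qquad\frac{G'(1)}{\sqrt\omega\,G(1)}=-1+o(1).
\end{equation}
By Cauchy's estimates, the $\nu$ derivatives of the last two quantities are $o(1)$ for $|\nu-\omega|\le\frac18$.

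For large $z$, substitute $t=\cot\tau+i$. With $\mathsf a=\frac N4+\frac{i\nu}2$ and $\mathsf a'=\frac N2-1-\mathsf a$,
$$G(z)=e^{iz^2/4}(-2i)^{\mathsf a'}\int_0^\infty e^{-z^2t/4}\,t^{\mathsf a-1}\Big(1+\frac{it}2\Big)^{\mathsf a'}dt .$$
We integrate along the ray $\arg t=\frac\pi2-\frac1\omega$. On this ray
$$|t^{\mathsf a-1}|\lesssim e^{-\pi\omega/4}|t|^{\Re\mathsf a-1},\qquad|e^{-z^2t/4}|\le e^{-z^2|t|/(8\omega)}.$$
The last factor of the integrand is $1+O(\omega|t|)$ for $|t|\le1$, and is bounded by $e^{C\omega}|t|^C$ for $|t|\geq1$. Let $\Gamma_{\rm E}$ be Euler's function. For $z\geq\omega^2$, Stirling's formula then gives
\begin{equation}\label{G2}
G=c_\nu z^{-\frac N2-i\nu}e^{iz^2/4}(1+h),\qquad|(z\partial_z)^kh|\le\omega^Cz^{-2}\quad(k\le2),
\end{equation}
where $c_\nu=(-2i)^{\mathsf a'}4^{\mathsf a}\Gamma_{\rm E}(\mathsf a)$ satisfies
\begin{equation}\label{cnu}
\log|c_\nu|=-\tfrac\pi2\omega+O(\log\omega),\qquad\partial_\omega\log|c_\nu|=-\tfrac\pi2+o(1).
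\end{equation}
The bound on $h$ also holds for $\partial_\nu h$, by Cauchy's estimates. Fix $z_1=\omega^{K_0}$, with $K_0$ so large that these bounds are at most $1/z$ for $z\geq z_1$.

For $1\le z\le z_1$, we compare $G$ with the decreasing function
$$g(z)=e^{-\pi\omega/2}+\int_0^{\pi/2}e^{-\omega\tau}k(\tau,z)\,d\tau .$$
The region $\tau\le\omega^{-2}$ is negligible, so $|\partial_\nu^j\partial_z^kG|\le\omega^Cg$ for $j\le1$ and $k\le2$. When $\nu=\omega$, the flux $z^{N-1}\Im(\bar GG')$ is constant, and equals $\frac12|c_\omega|^2$ by \eqref{G2}. Hence $|G|\geq\omega^{-C}e^{-\pi\omega}/g$. We also have $|G|\geq g-Ce^{-\pi\omega/2}$. Together these give $|G|\geq\omega^{-C}g$, and the bound on $\partial_\nu G$ extends this to $\nu=\omega+i\Gamma$.

In summary, for $\nu=\omega+i\Gamma$ the function $G$ does not vanish on $[1,\infty)$. With $l=\log(e^{-iz^2/4}G)$ and $1\le z\le t$,
\begin{equation}\label{G3}
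\begin{gathered}
|(z\partial_z)^kl|\le\omega^C\ \ (k=1,2),\qquad|\partial_\nu(z\partial_z)^kl|\le\omega^C(1+\log z)\ \ (k\le2),\\
|G(t)|\le\omega^C(t/z)^{\Gamma-\frac N2}|G(z)|.
\end{gathered}
\end{equation}

\step2{The solution for $z\geq1$}
Given $0<A\le e^{-\sqrt\omega/2}$, we look for $P=A\frac{G}{G(1)}(1+\phi)$ with $\phi(1)=0$. With $\varrho=z^{N-1}G^2$, it suffices to solve
\begin{equation}\label{outer}
\phi'(z)=\fr�ac1{\varrho(z)}\int_z^\infty\varrho F,\qquad F=\omega|P|^{p-1}(1+\phi).
\end{equation}
For any $F$ with $|F|+z|F'|\le z^{-19/10}$, the first formula implies
\begin{equation}\label{outer2}
z|\phi'|+|\phi''|\le\omega^Cz^{-19/10}.
\end{equation}
For $z\le z_1$ this follows directly from \eqref{G3}. For $z\geq z_1$, the function $q=\varrho'/\varrho$ satisfies $|q|\simeq z$ and $|q'|\lesssim1$. An integration by parts gives
$$\phi'=-\frac Fq-\frac1\varrho\int_z^\infty\varrho\Big(\frac Fq\Big)',\qquad\phi''=\frac q\varrho\int_z^\infty\varrho\Big(\frac Fq\Big)',$$
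and \eqref{outer2} follows.

Now $\omega|AG/G(1)|^{p-1}\le e^{-c\sqrt\omega}z^{-39/20}$. Therefore \eqref{outer} defines a contraction on the ball $\sup(|\phi|+z|\phi'|)\le\frac12$, and this contraction is $\mathcal C^1$ in $(\omega,\Gamma,A)$. By \eqref{G3}, a derivative in $\omega$ or $\Gamma$ costs at most a factor $\omega^C(1+\log z)$. We conclude that
\begin{equation}\label{outer3}
|\psi|+z|\psi'|\le e^{-c\sqrt\omega}\quad\text{for }\psi=\phi,\ \partial_\omega\phi,\ \partial_\Gamma\phi,\ A\partial_A\phi .
\end{equation}
The solution also satisfies \eqref{outer2}, so it has a limit at infinity.

\step3{The solution in the core}
On $[0,r_b]$ we write $P=Q_pe^{w+i\theta}$, with $w,\theta$ real functions of $r$ and $\theta(0)=0$. Let $\varrho_0=r^{N-1}Q_p^2$. The equation becomes
\begin{equation}\label{inner}
\begin{gathered}
\frac{(\varrho_0w')'}{\varrho_0}+Q_p^{p-1}(e^{(p-1)w}-1)+w'^2-\theta'^2+\frac{b^2r^2}4=0,\\
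\theta'=\frac{b\Gamma}{\varrho_0e^{2w}}\int_0^r\varrho_0e^{2w}.
\end{gathered}
\end{equation}
We impose $w'(0)=0$. We also require that $|P|$ and its derivative match those of step 2 at $r_b$. This means $A=Q_p(r_b)e^{w(r_b)}$ and
\begin{equation}\label{robin}
w'(r_b)=\varsigma:=\frac1{\sqrt\omega}\Re\Big(\frac{G'(1)}{G(1)}+\phi'(1)\Big)-\frac{Q_p'}{Q_p}(r_b).
\end{equation}

Consider first the linear problem
$$\varrho_0^{-1}(\varrho_0w')'+(p-1)Q_p^{p-1}w=S,\qquad w'(0)=0,\quad w'(r_b)=\varsigma .$$
Let $w_1,w_2$ be the homogeneous solutions with Cauchy data $(1,0)$ at $0$ and at $r_b$ respectively. For $1\le r\le r_b$ we have
$$\varrho_0\simeq e^{-2r},\qquad|w_1|+|w_1'|\lesssim e^{2r},\qquad|w_2|\lesssim1,\qquad|w_2'|\lesssim e^{-(p-1)r}.$$
Since $L_+$ has no radial kernel, the Wronskian $\varrho_0(w_1w_2'-w_1'w_2)$ stays away from zero as $r_b\to\infty$. With $c_0=\frac1{4N}$, variation of constants gives
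$$|w'(r)|\lesssim\int_0^{r_b}e^{-2c_0|r-t|}|S(t)|\,dt+e^{-2c_0(r_b-r)}|\varsigma|,$$
and $|w(0)|$ is bounded by the right side at $r=0$. Hence, for $d\in\{0,c_0\}$,
\begin{equation}\label{lin}
[w]_d:=|w(0)|+\|e^{-dr}w'\|_{L^1\cap L^\infty}\lesssim\|e^{-dr}S\|_{L^1}+e^{-dr_b}|\varsigma| .
\end{equation}

We return to \eqref{inner}--\eqref{robin}, on a small fixed ball for $[\,\cdot\,]_0$. We have $\|b^2r^2\|_{L^1(0,r_b)}\le b^{1/2}$ and $|\theta'|\le e^{-\omega+3\sqrt\omega}$. By \eqref{G1} and \eqref{outer3}, both $\varsigma$ and its derivative with respect to $w(r_b)$ are $o(1)$. The remaining terms are quadratic in $w$. The contraction principle gives a solution with $[w]_0=o(1)$. It is $\mathcal C^1$ in $(\omega,\Gamma)$, as one sees by rescaling the interval to $[0,1]$.

Let $\dot w=\partial_\omega w$ at fixed $r$. It solves the linear problem with
$$|S|\le o(1)\big(|\dot w'|+Q_p^{p-1}|\dot w|\big)+\omega^{-3}r^2+e^{-\omega}(1+[\dot w]_0),$$
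$$\dot w'(r_b)=\frac{d\varsigma}{d\omega}-\frac{w''(r_b)}{2\sqrt\omega}=o(1)(1+[\dot w]_0).$$
The derivative in $\Gamma$ is treated in the same way, and \eqref{lin} yields
\begin{equation}\label{wdot}
[\partial_\omega w]_0+[\partial_\Gamma w]_0=o(1),\qquad[\partial_\omega w]_{c_0}\lesssim\omega^{-3}.
\end{equation}

\step4{The choice of $\Gamma$}
Multiply the solution of step 2 by $e^{i\theta(r_b)}$. Then $P$ and $\Re(P_z/P)$ are continuous at $z=1$. It remains to make the flux $J=z^{N-1}\Im(\bar PP_z)$ continuous there. On both sides of $z=1$ we have $J_z=\Gamma z^{N-1}|P|^2$, so the condition is
$$\Gamma=\Xi(\omega,\Gamma):=J(z_1)\Big/\int_0^{z_1}|P|^2z^{N-1}dz .$$
This condition does not depend on the value of $z_1$, so we keep $z_1$ fixed when differentiating. By \eqref{G2}, \eqref{G3}, \eqref{outer3} and \eqref{wdot},
$$J(z_1)=\frac{A^2|c_\nu|^2z_1^{2\Gamma}}{2|G(1)|^2}(1+o(1)),\qquad\int_0^{z_1}|P|^2z^{N-1}dz=\omega^{-N/2}\Big(\int_0^\infty\varrho_0+o(1)\Big),$$
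and the errors have $o(1)$ derivatives in $\omega$ and $\Gamma$. Both $\log A$ and $\log|G(1)|$ are $O(\sqrt\omega)$, with $o(1)$ derivatives. Using \eqref{cnu}, we obtain
$$\log\Xi=-\pi\omega+O(\sqrt\omega),\qquad\partial_\omega\log\Xi=-\pi+o(1),\qquad|\partial_\Gamma\log\Xi|\le\omega^C .$$
Thus $\Xi(\omega,\cdot)$ is a contraction of $[-e^{-\omega},e^{-\omega}]$. Its fixed point is positive, is $\mathcal C^1$ in $\omega$, and satisfies \eqref{gamma}.

In the core, $\Phi_b=Q_pe^{W-ibr^2/4}$ with $W=w+i\theta$. By step 3 and \eqref{gamma}, $W$ and $W'$ are $o(1)$, while $\partial_bW$ and $\partial_bW'$ are $O(be^{c_0r})$. The function $W$ solves the elliptic equation
$$\Delta W+(2\nabla\log Q_p+\nabla W)\cdot\nabla W+Q_p^{p-1}(e^{(p-1)\Re W}-1)+\tfrac14b^2|y|^2=ib\Gamma,$$
so the same bounds hold for higher space derivatives. This proves (ii).

Part (iii) follows from these bounds when $r\le r_b$. When $r\geq r_b$, it follows from \eqref{G2}, \eqref{G3}, \eqref{outer2} and \eqref{outer3}. The $\mathcal C^1$ dependence in $X$, including at $b=0$, follows from (ii), (iii) and dominated convergence in the dyadic proof of \eqref{crit}. All the contractions depend continuously on $p$.
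\end{proof}

For small $\sc>0$, \eqref{gamma} shows that $\kappa(b)=\sc-\Gamma(b)$ has a unique zero $b^*$ in $(0,b_0)$, and that this zero is simple. We set $\Phi^*=\Phi_{b^*}$. The properties of $b^*$ and $\Phi^*$ listed in Theorem \ref{main} follow from Proposition \ref{profiles}.

\subsection{Geometrical decomposition}

Let $\Theta=\chi(y/r_b)\Phi_b$, where $\chi$ is a radial cut off function equal to $1$ for $|y|\le\frac12$ and to $0$ for $|y|\geq1$. We write $\Phi$ for $\Phi_b$. Suppose that $u(t)$ is close to $Q$ in $X$ up to scaling, translation and phase. Then we can write
\begin{equation}\label{dec}
u(t,x)=\frac{e^{i\gamma}}{\l^{\frac2{p-1}}}v\Big(\frac{x-x(t)}\l\Big),\qquad v=\Phi_b+\e,
\end{equation}
with $|b|+\|\e\|_X$ small and
\begin{equation}\label{orth}
(\e,DQ)=(\e,y_jQ)=(\e,iD^2Q)=(\e,iD\Theta)=0 .
\end{equation}
This is the implicit function theorem. Indeed, at $b=0$ and $p=p_c$ the tangent directions are $DQ$, $\partial_jQ$, $iQ$ and $-\frac i4|y|^2Q$. Their pairings with the functions in \eqref{orth} form an invertible triangular matrix, because
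\begin{equation}\label{mat}
(Q,DQ)=0,\quad(Q,D^2Q)=-\|DQ\|_2^2,\quad(|y|^2Q,DQ)=-\|yQ\|_2^2,\quad(\partial_jQ,y_jQ)\neq0.
\end{equation}
The parameters are $\mathcal C^1$ in time, since $u\in\mathcal C^1(H^{-1})$.

For a large number $B$, let $m=m_B$ be the Fourier multiplier $\min(1,|B\xi|^{1/4})$. We define
\begin{equation}\label{norms}
\begin{gathered}
\cN=\|\nabla\e\|_2^2+\|m\e\|_2^2,\qquad\cL=\int_{B|\xi|\le1}m^2|\hat\e|^2d\xi,\\
\cE=\int\big(|\nabla\e|^2+e^{-|y|}|\e|^2\big)+B^{-2}\cL .
\end{gathered}
\end{equation}
Then
\begin{equation}\label{comp}
\|\e\|_X^2+\cE+\cL\lesssim\cN\lesssim B^2\cE .
\end{equation}
Treating $B|\xi|\le1$ and $B|\xi|\geq1$ separately, we find $\|\e\|_{\dot H^\sigma}^2\lesssim\cE^\sigma\cN^{1-\sigma}$ for $\frac14\le\sigma\le1$. Let $\sigma_p=\frac N2-\frac N{p+1}$. Since $\sigma_p\geq\frac13$ and $\sigma_p(p+1)\geq2$, the Sobolev inequality gives
\begin{equation}\label{sob}
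\int|\e|^{p+1}\lesssim\cN^{\frac{p-1}2}\cE,\qquad\|\e\|^2_{\dot H^{1/2}}\lesssim(\cN\cE)^{\frac12},\qquad\|(1-m^j)\e\|_{p+1}\lesssim B^{-\frac13}\cL^{\frac12}
\end{equation}
for $j=1,2$. Finally, the Poincar\'e and Sobolev inequalities give, for fixed $c>0$,
\begin{equation}\label{loc}
\int e^{-c|y|}|\e|^q\lesssim\cE^{q/2}\qquad(1\le q\le p+1).
\end{equation}

\section{Control of the renormalized dynamics}\label{s3}

In this section $\sc\geq0$. We consider times at which \eqref{dec}--\eqref{orth} hold and a number $B$ has been chosen so that
\begin{equation}\label{ass}
|b|,\ \sc,\ \cN,\ B^{-1}\le\delta_0,\qquad B\le|b|^{-C_0},\qquad\fe\le B^{-3},
\end{equation}
where
$$\fe=|E(v)|+|\mathbf P(v)|=\l^{2-2\sc}|E(u_0)|+\l^{1-2\sc}|\mathbf P(u_0)| .$$
The constant $C_0\geq6$ is fixed in Proposition \ref{virial}, and $\delta_0$ is then taken small.

We write $\delta$ for any quantity that tends to $0$ with $\delta_0$. We write $|b|^\infty$ for any quantity bounded by $e^{-cr_b}$ times a fixed power of $B$. For small $\delta_0$ it is smaller than any given power of $|b|$, so the constants $c,C$ below do not depend on $C_0$. By Proposition \ref{profiles}, $\Gamma$ and $\Gamma'$ are $O(|b|^\infty)$. So are the $X$ norms of $\zeta$, $\Lambda\zeta$, $\nabla\zeta$ and $\partial_b\zeta$, where $\zeta=\Phi-\Theta$.

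\subsection{Preliminary estimates}

Let $ds/dt=\l^{-2}$, $a=-\l_s/\l$ and $\tilde\gamma=\gamma-s$. We set
$$R_1=f(\Phi+\e)-f(\Phi),\qquad R_2=R_1-f'(\Phi)\e,\qquad L=E''(\Phi)+1=-\Delta+1-f'(\Phi).$$
By \eqref{prof},
\begin{equation}\label{profE}
iE'(\Phi)=-i\Phi-b(\Lambda+\kappa)\Phi .
\end{equation}
The equation for $\e$ is therefore
\begin{equation}\label{eqe}
\partial_s\e=-iL\e+iR_2+\Big(-a\Lambda+\frac{x_s}\l\cdot\nabla-i\tilde\gamma_s\Big)\e+\Mod\Phi,
\end{equation}
where
$$\Mod=(b-a)\Lambda+\frac{x_s}\l\cdot\nabla-i\tilde\gamma_s-b_s\partial_b+b\kappa .$$
We also introduce $\fm=|a-b|+|x_s/\l|+|\tilde\gamma_s|+|b_s|$ and
$$E_2=E(\Phi+\e)-E(\Phi)-(E'(\Phi),\e),\qquad\cF=E_2+\tfrac12\|m\e\|_2^2 .$$

\begin{Lemma}\label{prelim}
Under \eqref{ass}, for $W=D\Theta$ and for $W=(\Lambda+\kappa)\Phi$,
\begin{gather}
2E(\Phi)=(\|Q\|_2^2+O(\delta))\kappa,\label{poh}\\
2E_2+(R_2,W)=H(\e)+O(\delta\cE),\label{quad}\\
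c\cE-C(B^{-2}\cL+\kappa^2+\fe^2)\le H(\e)\le C\cE,\label{coerH}\\
c\cN-C(\kappa^2+\fe^2)\le\cF\le C\cN,\label{coerF}\\
\fm\lesssim\cE^{\frac12}+|b\kappa|,\qquad|x_s/\l|\lesssim\delta\cE^{\frac12}+\fe .\label{mod}
\end{gather}
\end{Lemma}

\begin{proof}
\step1{Expansions}
Pair \eqref{profE} with $E'(\Phi)$. Since $(E'(\Phi),i\Phi)=0$, we get $(E'(\Phi),(\Lambda+\kappa)\Phi)=0$, first for $b\neq0$ and then for $b=0$ by continuity. This reads $(2-2\sc)E(\Phi)=-\kappa(E'(\Phi),\Phi)$. As $E'(Q_p)=-Q_p$, \eqref{poh} follows.

Let $\mu=\min(1,\frac2N)$. By homogeneity, the remainders in the second order Taylor expansions of $|\Phi+\e|^{p+1}$ and $|\Phi|f(\Phi+\e)$ in $\e$ are bounded by a multiple of
$$|\Phi|^{p-1-\mu}|\e|^{2+\mu}+|\Phi|^\mu|\e|^{p+1-\mu}+|\e|^{p+1}.$$
The last term is needed only for the first function, and its integral is $O(\delta\cE)$ by \eqref{sob}. In the core, $|W|\lesssim\langle y\rangle|\Phi|$ and $|\Phi|\lesssim e^{-|y|/2}$, so the other two terms contribute $O(\delta\cE)$ by \eqref{loc}. Outside the core, $|W|\le|b|^{-C}|\Phi|$. There every term containing a power of $|\Phi|$, the quadratic ones included, contributes $O(|b|^\infty\cN)=O(\delta\cE)$ by H\"older's inequality.

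In the remaining quadratic terms we may replace $(p,\Phi,W)$ by $(p_c,Q,DQ)$, with an error $O(\delta\cE)$. Writing $\e=\e_1+i\e_2$, we obtain
\begin{equation}\label{E2}
2E_2=\int|\nabla\e|^2-\int Q^{p_c-1}(p_c\e_1^2+\e_2^2)+O(\delta\cE),
\end{equation}
$$(R_2,W)=\frac2N\int Q^{p_c-2}DQ\,(p_c\e_1^2+\e_2^2)+O(\delta\cE).$$
The sum of these two identities is \eqref{quad}. The same estimates give
\begin{equation}\label{R1}
\|R_1\|_{\frac{p+1}p}\lesssim\cE^{\frac12},\qquad\int e^{-c|y|}|R_2|\lesssim\delta\cE^{\frac12}.
\end{equation}

\step2{Coercivity}
We have $(E'(\Phi),\e)=E(v)-E(\Phi)-E_2$. Expanding $\mathbf P(\Phi+\e)$ in the same way, with $\mathbf P(\Phi)=0$ and $|\mathbf P(\e)|\le\|\e\|_{\dot H^{1/2}}^2$, we find
\begin{equation}\label{degen}
|(\e,Q)|\lesssim\delta\cE^{\frac12}+|\kappa|+\fe,\qquad|(\e,i\nabla Q)|\lesssim\delta\cE^{\frac12}+\fe .
\end{equation}
By \eqref{orth}, $|(\e,iDQ)|\le\delta\cE^{1/2}$ and the other scalar products in the Spectral Property vanish. That property extends to $X$ by density, and \eqref{coerH} follows.

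Let $\tilde\e=m\e\in H^1$. By \eqref{E2} and \eqref{sob},
$$2\cF\geq(L_+\tilde\e_1,\tilde\e_1)+(L_-\tilde\e_2,\tilde\e_2)-\delta\cN,$$
with $L_\pm$ taken at $p=p_c$. By \eqref{mat} and the facts recalled in the introduction, this form is coercive in $H^1$ on the orthogonal complement of $Q$, $DQ$, $y_jQ$ and $iD^2Q$. The scalar products of $\tilde\e$ with these functions are controlled by \eqref{orth}, \eqref{degen} and \eqref{sob}. Since $\cN\lesssim\|\tilde\e\|_{H^1}^2$, we get \eqref{coerF}.

\step3{Modulation equations}
Differentiate \eqref{orth} in $s$ and use \eqref{eqe}. The terms containing $\e$ are $O((1+\fm)\cE^{1/2})$. Inverting the matrix described in \eqref{mat} gives the first bound in \eqref{mod}. In the equation for $(\e,y_jQ)$, the radial terms of $\Mod\Phi$ disappear, and
$$(-iL\e,y_jQ)=(\e,L(iy_jQ))=-2(\e,i\partial_jQ)+O(\delta\cE^{\frac12}).$$
The other terms containing $\e$ are $O(\delta\cE^{1/2})$, so \eqref{degen} gives the second bound.
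\end{proof}

We shall also use four identities. They come from differentiating \eqref{prof} with respect to phase, translation, scaling and $b$, and then multiplying by the cut off function:
\begin{equation}\label{alg}
\begin{aligned}
L(i\Theta)&\equiv-bD\Theta,&L\nabla\Theta&\equiv ib\nabla D\Theta,\\
L\Lambda\Theta&\equiv ib\Lambda D\Theta+2E'(\Phi),\qquad&L\partial_b\Theta&\equiv iD\Theta+ibD\partial_b\Theta .
\end{aligned}
\end{equation}
Here $\equiv$ means equality up to a function whose scalar product with $\e$ is $O(|b|^\infty\cE^{1/2})$. Note also that, by \eqref{orth},
\begin{equation}\label{almost}
(\e,i\Lambda D\Theta)=(\e,iD^2\Theta)=O(\delta\cE^{\frac12}),\qquad(\e,D\Theta)=O(\delta\cE^{\frac12}).
\end{equation}

\subsection{Local virial identity}

\begin{Prop}\label{virial}
Under \eqref{ass},
\begin{gather}
\tfrac14\|yQ\|_2^2\,b_s=H(\e)+\|Q\|_2^2\kappa+O\big(\delta\cE+\delta|\kappa|+\fe+|b|^\infty\cE^{\frac12}\big),\label{vir}\\
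b_s\geq c_1(\cE+\sc)-\delta B^{-2}\label{vir2}
\end{gather}
for some $c_1>0$. Moreover $C_0=C_0(N)$ can be chosen so that
\begin{equation}\label{star}
|a-b|+\frac\sc\beta\le\frac\beta2+j\frac{b_s}\beta
\end{equation}
whenever $C_0\le j\le6C_0$, $|b|\le\beta\le3\delta_0$ and $B^{-1}\le\beta^{C_0}$.
\end{Prop}

\begin{proof}
We differentiate the relation $(\e,iD\Theta)=0$. Since $D=\Lambda+\sc$, \eqref{alg} shows that the first two terms of \eqref{eqe} contribute
$$(R_2-L\e,D\Theta)=(R_2,D\Theta)-b(\e,iD^2\Theta)-2(E'(\Phi),\e)+O\big((\sc+|b|^\infty)\cE^{\frac12}\big).$$
The third term and the derivative of $\Theta$ contribute
$$a(\e,iD^2\Theta)-\frac{x_s}\l\cdot(\e,i\nabla D\Theta)-\tilde\gamma_s(\e,D\Theta)+O(\delta|b_s|).$$
Since $\Theta$ is radial and $(\Theta,D\Theta)=(D\Theta,iD\Theta)=0$, Proposition \ref{profiles} and \eqref{mat} give
$$(\Mod\Phi,iD\Theta)=-\big(\tfrac14\|yQ\|_2^2+O(\delta)\big)b_s+O\big((\sc+|b|^\infty)\fm+|b\kappa|\big).$$
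These three contributions add up to zero. We substitute $-2(E'(\Phi),\e)=2E_2+2E(\Phi)-2E(v)$. Then Lemma \ref{prelim}, \eqref{almost} and the bound $\sc\le|\kappa|+|b|^\infty$ give \eqref{vir}. The inequality \eqref{vir2} follows from \eqref{vir} and \eqref{coerH}, because $B^{-2}\cL+\fe+|b|^\infty\le\delta B^{-2}$.

By \eqref{mod}, $|a-b|\le\frac\beta4+C'\cE/\beta$ with $C'=C'(N)$. We choose $C_0\geq6$ such that $C_0c_1\geq\max(C',1)$. Then \eqref{vir2} implies \eqref{star}.
\end{proof}

\subsection{Mass ejection and the second monotonicity formula}

We now assume that $b>0$ and $B=b^{-C_0}$ on a time interval. Taking $\beta=b$ in \eqref{star}, we get
\begin{equation}\label{mono}
-\big(\log(\l B^k)\big)_s=a+kC_0\frac{b_s}b\geq\frac b2\qquad(1\le k\le6).
\end{equation}
Thus the cut off frequency $1/(\l B)$, seen in the original variables, increases even if $\l$ is not monotone. This is the reason for tying $B$ to $b$.

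\begin{Prop}\label{flux}
Under \eqref{ass}, with $b>0$ and $B=b^{-C_0}$, there is $c_2>0$ such that for almost every $s$,
\begin{equation}\label{second}
\cF_s\le-c_2b\cE+Cb\sc\cN+\frac Cb(\kappa^2+\fe^2).
\end{equation}
\end{Prop}

\begin{proof}
\step1{An exact identity}
Write $u=U+\tilde u$, where $U$ and $\tilde u$ correspond to $\Phi$ and $\e$ in \eqref{dec}. Then $U\in\mathcal C^1(X)$, $E'(U)\in\mathcal C(H^1)$ and $u\in\mathcal C(H^1)\cap\mathcal C^1(H^{-1})$. This justifies the following computations.

By \eqref{profE}, $\partial_tU$ corresponds in renormalized variables to $-iE'(\Phi)-\Mod\Phi$. Hence $\partial_t\tilde u$ corresponds to $i\Delta\e+iR_1+\Mod\Phi$. Conservation of energy gives
$$\frac d{dt}\big[E(u)-E(U)-(E'(U),\tilde u)\big]=-(E''(U)\tilde u,\partial_tU)+(E'(U),iE'(u)).$$
We rescale this identity and use $E'(v)=E'(\Phi)+E''(\Phi)\e-R_2$ to obtain
$$(E_2)_s+2(1-\sc)aE_2=(E''(\Phi)\e,\Mod\Phi)+(R_2,iE'(\Phi)).$$
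Next, $\|m\e\|_2^2=\l^{-2\sc}\|m_{\l B}\tilde u\|_2^2$, so
$$\tfrac12\big(\|m\e\|_2^2\big)_s=a\sc\|m\e\|_2^2+\tfrac14\big(\log(\l B)\big)_s\cL+(iR_1+\Mod\Phi,m^2\e).$$
Gauge invariance gives $(iR_1,\e)=(R_2,i\Phi)$. Adding the two identities and using \eqref{profE}, we find
\begin{equation}\label{ident}
\begin{aligned}
\cF_s={}&-2aE_2-b(R_2,(\Lambda+\kappa)\Phi)+\tfrac14\big(\log(\l B)\big)_s\cL+2a\sc\cF\\
&+(E''(\Phi)\e+m^2\e,\Mod\Phi)-(iR_1,(1-m^2)\e).
\end{aligned}
\end{equation}

\step2{The modulation terms}
The second line of \eqref{ident} equals
$$(\e,L\Mod\Theta)-(iR_1+\Mod\Theta,(1-m^2)\e)+O\big(b^\infty\cE^{\frac12}(\fm+|\kappa|)\big).$$
Since $B^{-1/3}\le b^2$, the middle term is $O(b^2\cL^{1/2}(\cE^{1/2}+|\kappa|))$ by \eqref{sob}, \eqref{R1} and \eqref{mod}. By \eqref{alg} and $(\e,iD\Theta)=0$, the first term is
\begin{multline*}
2(b-a)(E'(\Phi),\e)+b\Big[(b-a)(\e,iD^2\Theta)+\frac{x_s}\l\cdot(\e,i\nabla D\Theta)+\tilde\gamma_s(\e,D\Theta)\\
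-b_s(\e,iD\partial_b\Theta)+\kappa(\e,L\Theta)\Big]+O(b^\infty\fm\cE^{\frac12}).
\end{multline*}
The bracket is $O(\delta\cE+(|\kappa|+\fe)\cE^{1/2})$ by \eqref{mod}, \eqref{almost} and \eqref{vir}. The term in front of the bracket has no factor $b$, but it combines with the first term of \eqref{ident}:
$$-2aE_2+2(b-a)(E'(\Phi),\e)=-2bE_2+2(b-a)\big(E(v)-E(\Phi)\big).$$

\step3{Conclusion}
From \eqref{poh}, \eqref{quad}, \eqref{mod} and \eqref{mono} we now obtain
$$\cF_s\le-bH(\e)-\frac b8\cL+\delta b(\cE+\cL)+C\sc(b+\cE^{\frac12})\cN+C(|\kappa|+\fe)(\cE^{\frac12}+|\kappa|).$$
By \eqref{comp}, $\sc\cE^{1/2}\cN\le|\kappa|\cE^{1/2}+b^\infty\cE$. We conclude using \eqref{coerH} and Young's inequality.
\end{proof}

\section{Universality of the self similar regime}\label{s4}

\subsection{Trapping and convergence}

\begin{Prop}[Trapped region]\label{trap}
There are $\delta_1,\sigma_1>0$, depending only on $N$, with the following property. Let $0<\sc\le\sigma_1$, and let $u$ be an $H^1$ solution of \eqref{nls}. Suppose that at some time $t_0$ it satisfies \eqref{dec}--\eqref{orth} and, with $B=b^{-C_0}$,
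\begin{equation}\label{entry}
b\geq\sc,\qquad b+\cN+\fe B^3<\delta_1 .
\end{equation}
Then conclusion {\rm(ii)} of Theorem \ref{main} holds.
\end{Prop}

\begin{proof}
We keep $B=b^{-C_0}$. Let $I=[t_0,t_1)$ be the maximal interval on which the decomposition persists with $\sc/2<b<\delta_0$, $\cN<\delta_0$ and $\fe B^3<1$. Then \eqref{ass} holds on $I$.

\step1{The Lyapunov functional}
Define $b_\sharp$ by $b_\sharp^{2C_0}=C_1\sc$. By \eqref{comp}, we can fix $C_1=C_1(N)$ so that the term $Cb\sc\cN$ in \eqref{second} is at most $\frac12c_2b\cE$ when $b\geq b_\sharp$. For small $\sigma_1$ we have $\sc<b_\sharp<b^*$.

When $b\le b_\sharp$, \eqref{vir2} gives $b_s\geq\frac12c_1\sc$. Hence $b\geq\sc$ on $I$. It also follows that $Cb\sc\cN\le2bb_s$ when $b\le b_\sharp$. In both ranges of $b$, therefore,
\begin{equation}\label{W1}
\big(\cF+(b_\sharp^2-b^2)_+\big)_s\le-\frac{c_2}2b\cE+\frac Cb(\kappa^2+\fe^2).
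\end{equation}

Next we multiply \eqref{vir} by $\kappa$. If $\kappa\geq0$, we use the lower bound in \eqref{coerH} and $(B^{-2}\cL)^2\le B^{-2}\cE$. If $\kappa<0$, we use the upper bound in \eqref{coerH} and $|\kappa|\le\Gamma=O(b^\infty)$. In both cases Young's inequality gives
$$\kappa b_s\geq c\kappa^2-b^3\cE-C\fe^2 .$$
Thus the nonnegative function $\cK(b)=\int_b^{b^*}\kappa(\beta)\beta^{-3/2}d\beta$ satisfies
\begin{equation}\label{W2}
\cK(b)_s\le-cb^{-3/2}\kappa^2+b^{3/2}\cE+Cb^{-3/2}\fe^2 .
\end{equation}

Finally, $\fe B^3$ is a sum of nonnegative multiples of $(\l B^{3/j})^j$ with $\frac12\le j\le2$. By \eqref{mono},
\begin{equation}\label{W3}
(\fe B^3)_s\le-\tfrac14b\,\fe B^3 .
\end{equation}
Adding \eqref{W1}, \eqref{W2} and \eqref{W3}, we find that
$$\cW=\cF+(b_\sharp^2-b^2)_++\cK(b)+\fe B^3$$
satisfies
\begin{equation}\label{W}
\cW_s\le-c\big(b\cE+\kappa^2+b\,\fe B^3\big).
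\end{equation}
Since $|\kappa'|\le\delta$, we have $\kappa^2\le\delta\cK$. Hence, by \eqref{coerF},
\begin{equation}\label{Wlow}
\cW\gtrsim\cN+\kappa^2+\fe B^3 .
\end{equation}

\step2{Closing the bootstrap}
At $t_0$ we have $\cK(b)\le2\sc^{1/2}+b$. By \eqref{entry}, $\cW(t_0)$ therefore tends to $0$ with $\delta_1$ and $\sigma_1$, while $\delta_0$ stays fixed. By \eqref{gamma}, $\Gamma(\delta_0/2)\geq e^{-8/\delta_0}$ for all $p$. So for small $\delta_1$ and $\sigma_1$, \eqref{W} and \eqref{Wlow} give on $I$
$$\cN\le\frac{\delta_0}2,\qquad\fe B^3\le\frac12,\qquad\Gamma(b)\le\sc+|\kappa|<\Gamma\Big(\frac{\delta_0}2\Big).$$
The last inequality means $b<\delta_0/2$. All the bootstrap bounds are improved, so $t_1=T$.

If $s$ stayed bounded on $I$, then $\log\l$ would be bounded, because $|a|\le1$. Then $T$ would be finite with $\|\nabla u\|_2$ bounded, which is impossible. Thus $s\to\infty$.

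\step3{Convergence}
From now on the constants may depend on $p$ and $u$. We have $b\in[\sc,\delta_0]$, and $b^*$ is a simple zero of $\kappa$. Hence $\cN\le C\cE$ and
$$\cK(b)+(b_\sharp^2-b^2)_++(b-b^*)^2\le C\kappa^2.$$
So \eqref{W} implies $\cW_s\le-c\cW$. By \eqref{Wlow} and \eqref{mod}, there is $\eta_0=\eta_0(p)>0$ such that
$$\|\e\|_X+|b-b^*|+\fm\le Ce^{-\eta_0s}.$$
Integrating, $\l=\l_\infty e^{-b^*s}(1+O(e^{-\eta_0s}))$ for some $\l_\infty>0$. Therefore $T-t=\int_s^\infty\l^2ds$ is finite. Moreover, there are $x^*$ and $\gamma^*$ such that
$$\Big|\frac\l{\l^*}-1\Big|+\frac{|x(t)-x^*|}{\l^*}+\Big|\gamma-\gamma^*+\frac{\log\l^*}{b^*}\Big|\le Ce^{-\eta_0s}.$$
Since $\Lambda\Phi^*$ and $\nabla\Phi^*$ belong to $X$, and $b\mapsto\Phi_b\in X$ is $\mathcal C^1$, this proves \eqref{conv} with $\eta=\eta_0/(2b^*)$.

\step4{The limit at the blow up time}
Let $U^*$ be the exact solution given by \eqref{conv} with $\e^*=0$. As $t\to T$, it converges in $L^2_{\rm loc}$ to
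$$U^*(T)=c^*e^{i\gamma^*}|x-x^*|^{-\frac2{p-1}-\frac i{b^*}}.$$
The pair $(q,p+1)$ with $2/q=\sigma_p$ is Strichartz admissible. Let $Y_t=L^{q'}([t,T),L^{\frac{p+1}p})$. By scaling, \eqref{conv} gives
$$\|f(u)\|_{Y_t}\le C\l^*(t)^{\sc},\qquad\|f(u)-f(U^*)\|_{Y_t}\le C\l^*(t)^{\sc+2\eta}.$$
By the Strichartz estimates \cite{Caz}, $u(t)$ converges in $L^2$ to some $u^*$, and
$$\big\|u^*-U^*(T)-e^{i(T-t)\Delta}(u-U^*)(t)\big\|_2\le C\l^*(t)^{\sc+2\eta}.$$
Also $\|(u-U^*)(t)\|_{\dot H^{1/4}}\le C\l^*(t)^{\sc-\frac14+2\eta}$. We choose $t$ with $\l^*(t)=R$ and use $\|g\|_{L^2(|x-x^*|\le R)}\lesssim R^{1/4}\|g\|_{\dot H^{1/4}}$. This gives \eqref{trace}.
\end{proof}

To reach \eqref{entry}, we use the fact that $\l$ cannot decrease much before $b$ becomes positive.

\begin{Lemma}\label{slow}
Let $h(s)\in(0,\delta_0]$ be $\mathcal C^1$ and nonincreasing on $[s_1,s_2]$. Suppose that on this interval $b<h$, and that \eqref{ass} holds with $B=\max(|b|,h)^{-C_0}$. Then
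$$\log\frac{\l(s_1)}{\l(s_2)}\le2\int_{s_1}^{s_2}(h-\sc)\,ds+C_0\log\frac1{h(s_2)} .$$
\end{Lemma}

\begin{proof}
The function $\beta=2h-b$ satisfies $\max(|b|,h)\le\beta\le3\delta_0\le\frac12$ and $b_s\le-\beta_s$. By \eqref{star},
$$a\le b+\frac\beta2-\frac\sc\beta+C_0\frac{b_s}\beta\le2(h-\sc)-C_0\frac{\beta_s}\beta .$$
It remains to integrate.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We may assume $u_0\ne0$, and by scaling that $\|\nabla u_0\|_2=1$. Here $o(1)$ refers to the limit $\alpha^*\to0$, $p\to p_c$. By \eqref{size}, $\|u_0\|_2\le\|Q\|_2+o(1)$, and hence $|E(u_0)|+|\mathbf P(u_0)|\lesssim1$. Let $K=7C_0+4$. If $\|\nabla u\|_2\le\sc^{-K}$ on $[0,T)$, then $T=\infty$ and (i) holds. We therefore assume that
\begin{equation}\label{thresh}
\|\nabla u(t)\|_2>\sc^{-K}\|\nabla u_0\|_2\quad\text{for some }t\in[0,T).
\end{equation}

\step1{Closeness to the ground state}
Define $\ell(t)$ by $\ell^{1-\sc}\|\nabla u(t)\|_2=\|\nabla Q\|_2$. By \eqref{thresh}, there is an interval $[t_1,t_2]$ with
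$$\ell(t_1)=\sc^{6C_0+2},\qquad\ell(t_2)=\sc^{7C_0+3},$$
on which $\ell$ stays between these two values. There $\ell^{-\sc}=1+o(1)$. Hence $\tilde v=\ell^{\frac2{p-1}}u(t,\ell\,\cdot)$ satisfies
$$\|\tilde v\|_2\le\|Q\|_2+o(1),\qquad\|\nabla\tilde v\|_2=\|\nabla Q\|_2,\qquad E(\tilde v)=o(1).$$
Since $\tilde v$ is bounded in $H^1$, its energy for the exponent $p_c$ is also $o(1)$. By the variational characterization of the ground state \cite{W0,MR1}, these properties imply $\|\tilde v-Q\|_{H^1}=o(1)$ after a translation and a phase rotation.

Thus \eqref{dec}--\eqref{orth} hold on $[t_1,t_2]$, with $\l/\ell=1+o(1)$, $b=o(1)$ and $\|v-Q\|_{H^1}=o(1)$. Take $B=\max(|b|,\sc)^{-C_0}$. Writing $\e=(v-Q)+(Q-\Theta)-\zeta$, we see that $\cN=o(1)$. Moreover $\fe B^3\le\l^{1/2}\sc^{-3C_0}\lesssim\sc$. So, for small $\alpha^*$ and $p^*-p_c$, both \eqref{ass} and the bound $|b|+\cN+\fe B^3<\delta_1$ hold on $[t_1,t_2]$.

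\step2{Entry into the trapped region}
Suppose that $b<\sc$ on the whole of $[t_1,t_2]$. Lemma \ref{slow} with $h=\sc$ then gives
$$(C_0+1)|\log\sc|-o(1)\le C_0|\log\sc|,$$
which is false. Hence $b(t_0)\geq\sc$ for some $t_0\in[t_1,t_2]$. At this time $B=b^{-C_0}$ and \eqref{entry} holds. Proposition \ref{trap} gives (ii).

We have shown that, under \eqref{size}, conclusion (ii) is equivalent to \eqref{thresh}. This is an open condition on $u_0$, by continuity of the flow. \qed

\subsection{Proof of Theorem \ref{large}}

Let $u$ be the solution with $p=p_c$, so that $\sc=0$.

\step1{Decomposition near the blow up time}
Let $v$ be the renormalization of $u$ by the parameters in \eqref{loglog}. Then $v-Q$ is the sum of a rescaled copy of $u^*$ and a term that tends to $0$ in $L^2$. For any choice of $B(t)\geq1$ with $\l B\to0$, it follows that
\begin{equation}\label{hf}
\|m_B(v-Q)\|_2\le\|m_{\l B}u^*\|_2+o(1)\to0\qquad\text{as }t\to T .
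\end{equation}
Take first $B=1$. Since $\|\nabla v\|_2$ is bounded, $v\to Q$ in $\dot H^{1/4}\cap L^{p_c+1}$. Since $E(v)\to0=E(Q)$, we also have $\|\nabla v\|_2\to\|\nabla Q\|_2$, and so $v\to Q$ in $X$. Hence \eqref{dec}--\eqref{orth} hold near $T$, with $b\to0$, after an $o(1)$ change of the renormalized parameters. This change preserves \eqref{loglog} and \eqref{hf}.

By \eqref{loglog}, $s\to\infty$ and $s\le C(u_0)|\log(T-t)|^2$. Thus $\l\le e^{-c(u_0)\sqrt s}$ for large $s$. Take $h=s^{-2}$ and $B=\max(|b|,h)^{-C_0}\le s^{2C_0}$. Then $\l B\to0$ and $\fe B^3\to0$. By \eqref{hf}, also $\cN\to0$.

\step2{Entry and perturbation}
If $b<s^{-2}$ for all large $s$, then Lemma \ref{slow} gives $\log(1/\l)\le C(u_0)+2C_0\log s$. This contradicts the decay of $\l$. So there are arbitrarily late times with $b\geq s^{-2}$. At one of them, say $t_0$, we have
$$b>0,\qquad B=b^{-C_0},\qquad b+\cN+\fe B^3<\delta_1 .$$
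By the subcritical Cauchy theory \cite{Caz}, the solution at time $t_0$ depends continuously in $H^1$ on $p$ and on the data. So do its decomposition and the quantities $b$, $\cN$ and $\fe$. Hence \eqref{entry} holds at $t_0$ for all data near $u_0$ and all $p>p_c$ close enough to $p_c$. Proposition \ref{trap} completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BMR} Y. Bahri, Y. Martel, P. Rapha\"el, Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations, Ann. Henri Poincar\'e 22 (2021), 1701--1749.

\bibitem{BC} H. Berestycki, T. Cazenave, Instabilit\'e des \'etats stationnaires dans les \'equations de Schr\"odinger et de Klein--Gordon non lin\'eaires, C. R. Acad. Sci. Paris 293 (1981), 489--492.

\bibitem{Caz} T. Cazenave, Semilinear Schr\"odinger equations, Courant Lecture Notes 10, AMS, 2003.

\bibitem{DF} J. Dahne, J.-L. Figueras, Self-similar singular solutions to the nonlinear Schr\"odinger and the complex Ginzburg--Landau equations, arXiv:2410.05480.

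\bibitem{DS} R. Donninger, B. Sch\"orkhuber, Self-similar blowup for the cubic Schr\"odinger equation, arXiv:2406.16597.

\bibitem{DWZ} D. Du, Y. Wu, K. Zhang, On blow-up criterion for the nonlinear Schr\"odinger equation, Discrete Contin. Dyn. Syst. 36 (2016), 3639--3650.

\bibitem{FMR} G. Fibich, F. Merle, P. Rapha\"el, Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schr\"odinger equation, Phys. D 220 (2006), 1--13.

\bibitem{HPR} J. Holmer, G. Perelman, S. Roudenko, A solution to the focusing 3d NLS that blows up on a contracting sphere, Trans. Amer. Math. Soc. 367 (2015), 3847--3872.

\bibitem{KTV} R. Killip, T. Tao, M. Visan, The cubic nonlinear Schr\"odinger equation in two dimensions with radial data, J. Eur. Math. Soc. 11 (2009), 1203--1258.

\bibitem{KL} N. Kopell, M. Landman, Spatial structure of the focusing singularity of the nonlinear Schr\"odinger equation: a geometrical analysis, SIAM J. Appl. Math. 55 (1995), 1297--1323.

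\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem{Li1} Z. Li, On stability of self-similar blowup for mass supercritical NLS, arXiv:2304.02078.

\bibitem{Li2} Z. Li, Mode stability for self-similar blowup of slightly supercritical NLS: I. Low-energy spectrum, arXiv:2507.11248; II. High-energy spectrum, preprint, 2025.

\bibitem{MR1} F. Merle, P. Rapha\"el, The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation, Ann. of Math. 161 (2005), 157--222.

\bibitem{MR3} F. Merle, P. Rapha\"el, On universality of blow-up profile for $L^2$ critical nonlinear Schr\"odinger equation, Invent. Math. 156 (2004), 565--672.

\bibitem{MR4} F. Merle, P. Rapha\"el, On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation, J. Amer. Math. Soc. 19 (2006), 37--90.

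\bibitem{MR5} F. Merle, P. Rapha\"el, Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation, Comm. Math. Phys. 253 (2005), 675--704.

\bibitem{MRS} F. Merle, P. Rapha\"el, J. Szeftel, Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations, Geom. Funct. Anal. 20 (2010), 1028--1071; arXiv:0907.4098.

\bibitem{MRS2} F. Merle, P. Rapha\"el, J. Szeftel, On collapsing ring blow-up solutions to the mass supercritical nonlinear Schr\"odinger equation, Duke Math. J. 163 (2014), 369--431.

\bibitem{P} G. Perelman, On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation, Ann. Henri Poincar\'e 2 (2001), 605--673.

\bibitem{SS} C. Sulem, P.-L. Sulem, The nonlinear Schr\"odinger equation. Self-focusing and wave collapse, Springer, 1999.

\bibitem{W0} M. I. Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, Comm. Math. Phys. 87 (1983), 567--576.

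\bibitem{W} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985), 472--491.

\bibitem{Y} B. Yang, Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation, arXiv:2611.40675.

\bibitem{Z} Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$, preprint, arXiv:2612.14554.

\end{thebibliography}
\end{document}
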